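\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sF}{\mathsf F}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\epf}{\ \rule{4pt}{4pt}\medskip}

\newtheoremstyle{upright}{8pt}{8pt}{}{}{\bfseries}{:}{ }{}
\theoremstyle{upright}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf Anti-self-dual Hermitian metrics\\[3mm] on Kato surfaces}
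\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
\hspace{0.1\linewidth}
\begin{minipage}[t]{0.75\linewidth}
{\bf Abstract}\\
We construct anti-self-dual Hermitian metrics on intermediate Kato
surfaces. Every configuration of rational curves which occurs on a Kato
surface is shown to occur on an anti-self-dual Hermitian one. If the
configuration satisfies an explicit inequality, then all Kato surfaces
carrying it have such a metric. The inequality holds for all but an
exponentially small proportion of the combinatorial types with a given
second Betti number. The metrics come from scalar-flat K\"ahler metrics on
the cyclic covering, modelled on an infinite chain of Burns metrics.
\end{minipage}
}

{\small\tableofcontents}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Which compact complex surfaces have a Hermitian metric with anti-self-dual
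Weyl tensor? This problem goes back to C.~Boyer \cite{Bo}. When $b_1$ is
even, it is the existence problem for scalar-flat K\"ahler metrics. This
paper deals with odd $b_1$.

\subsection{Anti-self-dual Hermitian surfaces: known examples}

A Hermitian metric on a complex surface is {\bf anti-self-dual} (ASD) if
$W^+=0$ for the complex orientation. This condition is conformally
invariant, and a K\"ahler metric satisfies it exactly when its scalar
curvature vanishes. Suppose that a covering $\tilde S$ of a surface $S$ has
a scalar-flat K\"ahler metric, on which the deck group acts by homotheties.
Then its conformal class descends to an ASD Hermitian conformal class on
$S$. Boyer proved that every compact ASD Hermitian surface arises in this
way, and that those with odd $b_1$ belong to class VII.

For $b_2=0$ the metric is conformally flat, and the surface is a Hopf
surface (\cite{P}). The known minimal class VII surfaces with $b_2>0$ are
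the {\bf Kato surfaces}, that is, those which contain a global spherical
shell (\cite{K}, \cite{D}). They form three classes:
\begin{description}
\item[(a)] Enoki surfaces, among which we count the parabolic Inoue
surfaces;
\item[(b)] Inoue--Hirzebruch surfaces, also called hyperbolic and half
Inoue surfaces;
\item[(c)] intermediate surfaces, whose curves form a cycle with at least
one branch attached.
\end{description}
M.~Brunella \cite{Br} showed that all of them are locally conformally
K\"ahler. ASD Hermitian metrics were constructed by C.~LeBrun \cite{L2} on
certain blown-up Hopf surfaces and parabolic Inoue surfaces. A.~Fujiki and
M.~Pontecorvo \cite{FP} constructed them on all surfaces of class (b), on
parabolic Inoue surfaces, and on certain blow-ups and small deformations of
these.

Almost all configurations of curves belong to class (c). To our knowledge,
no surface of this class was known to have an ASD Hermitian metric.

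\subsection{Existence theorems}

A Kato surface with $b_2=b$ is built from a periodic sequence of infinitely
near blow-ups, of period $b$. Its {\bf type} is a cyclic word of length $b$
which records the exceptional curves passing through each centre
(Definition \ref{def:type}). The type determines the dual graph and the
self-intersections of the rational curves. Our first result says that the
type is never an obstruction.

\begin{theorem}\label{thm:A}
Every Kato surface can be deformed, through Kato surfaces of the same type,
to a surface with an ASD Hermitian metric.
\end{theorem}

\pf Combine Claim \ref{cl:adapted} and Theorem \ref{thm:main}. \epf

For most types no deformation is needed. To each branch of an intermediate
type we attach a positive rational number $e_i$, and we call the type
{\bf expanding} if $\prod e_i>1$ (Definition \ref{def:exp}).

\begin{theorem}\label{thm:B}
Let $S$ be any intermediate Kato surface of expanding type. Then $S$ admits
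an ASD Hermitian metric.
\end{theorem}

\pf See Section \ref{sec:exp}. \epf

For instance, this applies to the surfaces defined by the germs
\[
 (x,y)\mapsto\big(x^p(1+y),\,\lambda x\big),\qquad p\geq3,\quad \lambda\in\C^*.
\]

\begin{theorem}\label{thm:C}
There is a constant $\vartheta<1$ such that, among all types of Kato
surfaces with $b_2=b$, the proportion of expanding intermediate types is
$1-O(\vartheta^b)$.
\end{theorem}

\pf See Section \ref{sec:count}. \epf

We do not obtain a metric on every Kato surface. For the Enoki type and for
the non-expanding intermediate types we prove only Theorem \ref{thm:A}.

\subsection{Chains of Burns metrics}

The cyclic covering of a Kato surface is an infinite chain of punctured
copies of the blow-up of $\C^2$. We put a Burns metric on each copy, much
smaller than the one on the preceding copy, and perturb the result to a
scalar-flat metric.

Closing up a small copy of a K\"ahler manifold with the manifold itself is
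the idea of \cite{Br}. Self-connected sums of ASD manifolds are used in
\cite{FP}, by the twistor method of \cite{DF}. Our analysis is modelled on
the blow-up theory of K\"ahler metrics of constant scalar curvature, due to
C.~Arezzo and F.~Pacard \cite{AP}; see also \cite[Chapter 8]{Sz}.

A periodic chain has a difficulty which a single blow-up does not have. The
K\"ahler potential must scale like the square of the distance, and $2$ is
an indicial root of the linearized equation. Geometrically, a change of the
metric at one centre changes the next Burns metric, and this change could
travel all the way around the cycle. In complex dimension 2 it can be
stopped after one step, by adjusting the area of the exceptional curve
(Lemma \ref{lem:burns}). Only a constant factor is passed on, and it is
absorbed into the monodromy of the K\"ahler form.

The construction needs long necks between consecutive copies. In general,
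stretching the necks changes the complex structure. For an expanding type
we show that all necks can be stretched at once without changing it.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Kato surfaces}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The general facts on Kato surfaces used here are taken from \cite{D}.

\subsection{Kato data}

Let $Y$ be the blow-up of $\C^2$ at the origin and $E\subset Y$ the
exceptional curve. We denote by $z=(z_1,z_2)$ the coordinates on $\C^2$,
and by $o\in E$ the direction of the first axis. Near $o$ we use the chart
$\xi=(\xi_1,\xi_2)$ in which the blow-down is
\[
 \beta(\xi)=(\xi_1,\xi_1\xi_2).
\]

\begin{definition}
A {\bf Kato datum} is a sequence $\sigma=(\sigma_j)_{j\in\Z}$ of invertible
holomorphic germs $\sigma_j:(\C^2,0)\to(Y,o)$ with $\sigma_{j+b}=\sigma_j$.
For $t\in(\C^*)^b$ put
\begin{equation}\label{eq:germ}
 \Phi_{\sigma,t}=(\beta\circ\sigma_1\circ t_1)\circ\dots\circ
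 (\beta\circ\sigma_b\circ t_b),
\end{equation}
where $t_j$ acts on $\C^2$ by scalar multiplication.
\end{definition}

Take copies $(Y_j,E_j,o_j)$ of $(Y,E,o)$, $j\in\Z$. The germ
$\sigma_j\circ t_j$ identifies a neighbourhood of $E_{j+1}$ with a
neighbourhood of the exceptional curve in the blow-up of $Y_j$ at $o_j$.
This gives a periodic tower of blow-ups.

Assume that $\Phi_{\sigma,t}$ is a contraction. Take a suitable ball in
$\C^2$ and perform the $b$ blow-ups which create $E_1,\dots,E_b$. Remove
the image of the ball under $\sigma_b\circ t_b$, and identify the two
boundary spheres. The result is a Kato surface $S(\sigma,t)$ with $b_2=b$.
Up to isomorphism, it depends only on the conjugacy class of
$\Phi_{\sigma,t}$, and it does not change when the indices are shifted.
Every Kato surface is of the form $S(\sigma,1)$. The differential of
$\Phi_{\sigma,t}$ at $0$ is $t_1\cdots t_b$ times that of
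$\Phi_{\sigma,1}$. Hence $S(\sigma,t)$ is always defined for small $t$, and
it is defined for all $0<|t_j|\leq1$ if $S(\sigma,1)$ is.

\subsection{The type of a Kato surface}

We use the same name for a curve and for its strict transforms. The
exceptional curves have normal crossings, so $o_j$ lies on $E_j$ and on at
most one curve $E_i$ with $i<j$.

\begin{definition}\label{def:type}
Give $o_j$ the letter $\sF$ if there is no such curve, the letter $\sA$ if
$i=j-1$, and the letter $\sB$ if $i<j-1$. Points with the letter $\sF$ are
called {\bf free}. The resulting cyclic word of length $b$ is
{\bf the type} of the surface.
\end{definition}

Every run of letters $\sB$ is preceded by $\sA$. Thus a type does not
contain $\sF\sB$, and it is not $\sB^b$. Conversely, each such cyclic word
is realized by linear germs: one sends the first axis by $\sigma_j$ to
$\{\xi_1=0\}$, to $\{\xi_2=0\}$ or to a third line, according as $o_{j+1}$
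is to have the letter $\sA$, $\sB$ or $\sF$. Enoki surfaces have type
$\sF^b$, and Inoue--Hirzebruch surfaces have the types without $\sF$. The
other types are the intermediate ones.

\begin{claim}\label{cl:adapted}
Every Kato surface is isomorphic to $S(\sigma,1)$ for a datum $\sigma$ such
that all the surfaces $S(\sigma,t)$, $0<|t_j|\leq1$, have the same type.
\end{claim}

\pf At each centre $o_j$ of the tower choose, periodically in $j$, local
coordinates in which the exceptional curves through $o_j$ are straight
lines, and $o_{j+1}$ is the direction of the first axis. Use them as the
coordinates $z$ of $Y_{j+1}$. This gives a datum $\sigma$ whose germ is
conjugate to the original one.

We show by induction on $j-i$ that the relation $o_j\in E_i$ does not
depend on $t$, and that when it holds, the germ of $E_i$ at $o_j$ is
$\{\xi_1=0\}$ for $i=j$ and $\{\xi_2=0\}$ for $i<j$. Indeed, the preimage
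of this germ under $\sigma_j$ is a line, so its preimage under
$\sigma_j\circ t_j$ is the same line. The strict transform of a line
contains $o$ only if it is the first axis, and then it is $\{\xi_2=0\}$.
\epf

\subsection{Unitary data}

A Kato datum is called {\bf unitary} if all differentials $d\sigma_j(0)$,
computed in the chart $\xi$, are unitary matrices.

\begin{lemma}\label{lem:unitary}
For each Kato datum $\sigma$ there are a unitary datum $\sigma'$ and
numbers $k_j>0$ such that $\Phi_{\sigma,t}$ is conjugate to
$\Phi_{\sigma',(k_jt_j)}$ for all $t$. They can be chosen to depend
continuously on $\sigma$.
\end{lemma}

\pf A triangular map $g(z)=(az_1+cz_2,\,dz_2)$ with $a,d>0$ lifts to an
automorphism $\hat g$ of $Y$ fixing $o$:
\[
 \hat g(\xi)=\Big(\xi_1(a+c\xi_2),\ \frac{d\cdot\xi_2}{a+c\xi_2}\Big),
 \qquad \beta\circ\hat g=g\circ\beta .
\]
The differential of $\hat g$ at $o$ is $\diag(a,d/a)$. It becomes scalar
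when $g$ is multiplied by $d/a^2$. By the Gram--Schmidt process we can
therefore choose triangular maps $g_j$ such that $d\sigma_j(0)\,g_{j+1}$ is
a positive multiple of a unitary matrix, and $\hat g_j$ has scalar
differential at $o$. Then the differential of
$\hat g_j^{-1}\circ\sigma_j\circ g_{j+1}$ is a unitary matrix times some
$k_j>0$. Write this germ as $\sigma_j'\circ k_j$. Since $g_j$ commutes with
scalars, $\Phi_{\sigma',(k_jt_j)}=g_1^{-1}\circ\Phi_{\sigma,t}\circ g_1$.
\epf

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Burns metrics with a marked point}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We write $s(\omega)=g^{i\bar j}R_{i\bar j}$ for the scalar curvature of a
K\"ahler form $\omega$. The symbol $\Delta$ always denotes the flat
operator $\sum\partial_i\partial_{\bar i}$ in the coordinates being used.
At the standard flat metric, the linearization of
$u\mapsto s(\omega+\ddb u)$ is $-\Delta^2$.

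\subsection{The forms $\omega_H$}

The {\bf Burns metric} $\omega_Y=\ddb(|z|^2+\log|z|^2)$ extends from
$\C^2\setminus0$ to a scalar-flat K\"ahler metric on $Y$ (see \cite{L1}).
Let $\mathcal H$ be the set of positive definite Hermitian forms $H(z)$ on
$\C^2$ which take the value $1$ on the vector $(1,0)$. Denote by
$H_{\rm st}$ the form $|z|^2$. For $H\in\mathcal H$ put
\[
 \omega_H=\ddb\Big(H(z)+\frac{\log H(z)}{\det H}\Big).
\]
This is a constant multiple of the pullback of $\omega_Y$ by a linear map.
Hence it is a scalar-flat K\"ahler form on $Y$. The coefficient of the
logarithm is chosen for the sake of the next lemma.

\begin{lemma}\label{lem:burns}
At the point $o$ we have $\omega_H=\ddb|\xi|^2$, for all $H\in\mathcal H$.
\end{lemma}

\pf Write $H(z)=|z_1+cz_2|^2+m|z_2|^2$, where $m=\det H$. A potential of
$\omega_H$ near $o$ is
\[
 \phi_H=|\xi_1|^2\big(|1+c\xi_2|^2+m|\xi_2|^2\big)
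 +\frac1m\log\Big(1+\frac{m|\xi_2|^2}{|1+c\xi_2|^2}\Big),
\]
and $\phi_H=|\xi|^2+O(|\xi|^3)$. \epf

For $H=H_{\rm st}$ we even have $\phi_H=|\xi|^2+O(|\xi|^4)$.

\subsection{Weighted spaces}

Fix a smooth positive function $r$ on $Y\setminus o$, equal to $|\xi|$ near
$o$ and to $|z|$ near infinity. The metric $r^{-2}\omega_Y$ has two
cylindrical ends. We denote by $\mathcal C^k$ the space of functions which
are bounded in the H\"older norm $C^{k,1/2}$ of this metric. The same
notation is used on subsets of $\C^2\setminus0$, with the metric
$|z|^{-2}|dz|^2$. For a positive function $\varphi$, the space
$\varphi\,\mathcal C^k$ has the norm $\|u/\varphi\|_{\mathcal C^k}$. Put
\[
 w=(r+r^{-1})^{-1/2},\qquad
 \mathcal F=w\,\mathcal C^0,\qquad
 \mathcal E=\mathcal P\oplus r^2w\,\mathcal C^4 .
\]
Here $\mathcal P$ is the space of real polynomials of degree at most 2 in
$\xi,\bar\xi$, multiplied by a fixed cut-off function equal to 1 near $o$.
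Thus an element of $\mathcal E$ is $O(|z|^{3/2})$ at infinity, and at $o$
it has a Taylor expansion of order 2 with remainder $O(|\xi|^{5/2})$.

Let $L$ be the linearization of $u\mapsto s(\omega_Y+\ddb u)$ at $u=0$.

\begin{lemma}\label{lem:S}
The formula $\mathcal S(H,u)=r^2s(\omega_H+\ddb u)$ defines a smooth map
from a neighbourhood of $(H_{\rm st},0)$ in $\mathcal H\times\mathcal E$ to
$\mathcal F$. We have $\mathcal S(H,0)=0$, and the differential of
$\mathcal S$ at $(H_{\rm st},0)$ is $(\dot H,u)\mapsto r^2Lu$.
\end{lemma}

\pf Write $u=u'+u''$ with $u'\in\mathcal P$ and $u''\in r^2w\,\mathcal C^4$.
The function $s(\omega_H+\ddb u')$ is smooth on $Y$, has support in a fixed
compact set, and depends smoothly on $(H,u')$. So $\mathcal S(H,u')$ is a
smooth function of $(H,u')$ with values in $\mathcal F$.

On either end, $r^2$ times the scalar curvature is a fixed rational
function of the scaled derivatives $r^{k-2}\nabla^k$, $k=2,3,4$, of a
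potential. For our metrics these derivatives are bounded in $\mathcal C^0$,
and the denominator stays away from zero. By Taylor's formula,
$\mathcal S(H,u)-\mathcal S(H,u')$ is a linear combination of the scaled
derivatives of $u''$, which lie in $w\,\mathcal C^0$. Its coefficients are
smooth functions of $(H,u)$ with values in the Banach algebra
$\mathcal C^0$. The same holds on the compact part of $Y\setminus o$. This
proves smoothness. The other assertions follow from $s(\omega_H)=0$. \epf

\subsection{A right inverse}

We need two known facts.
\begin{description}
\item[(i)] For $\mu\notin\Z$, the operator
$\Delta^2:|z|^{\mu}\mathcal C^4\to|z|^{\mu-4}\mathcal C^0$ on
$\C^2\setminus0$ is an isomorphism. This follows by applying twice the
corresponding statement for $\Delta$ (\cite[Chapter 8]{Sz}).
\item[(ii)] Let $C^{k,1/2}_\mu(Y)$ be the space of functions of class
$C^{k,1/2}$ on all of $Y$ which belong to $|z|^\mu\mathcal C^k$ near
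infinity. For $0<\mu<1$, the operator
$L:C^{4,1/2}_\mu(Y)\to C^{0,1/2}_{\mu-4}(Y)$ is surjective, and its kernel
consists of constants (\cite[Section 5]{AP}). In particular, it has a
bounded right inverse.
\end{description}

\begin{proposition}\label{prop:P}
There is a bounded linear operator $P:\mathcal F\to\mathcal E$ such that
$r^2LPf=f$ on $Y\setminus o$.
\end{proposition}

\pf Choose cut-off functions $\chi_o$ and $\chi_\infty$, supported on the
two ends and equal to 1 near $o$ and near infinity respectively. Given
$f\in\mathcal F$, use (i) in the coordinates $\xi$ and $z$ to solve
\[
 -\Delta^2v_o=\chi_o r^{-2}f,\quad v_o\in|\xi|^{5/2}\mathcal C^4,
 \qquad
 -\Delta^2v_\infty=\chi_\infty r^{-2}f,\quad v_\infty\in|z|^{3/2}\mathcal C^4 .
\]
Let $f'=r^{-2}f-L(\chi_ov_o+\chi_\infty v_\infty)$. The Burns metric
differs from the flat one by $O(|\xi|^2)$ at $o$ and by $O(|z|^{-2})$ at
infinity, with the corresponding bounds on derivatives. Therefore
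$f'\in|\xi|^{1/2}\mathcal C^0$ near $o$, and
$f'\in|z|^{-9/2}\mathcal C^0$ near infinity. The first condition implies
that $f'$ extends across $o$ as a function of class $C^{0,1/2}$. Hence
$f'\in C^{0,1/2}_{-7/2}(Y)$, and (ii) gives $v\in C^{4,1/2}_{1/2}(Y)$ with
$Lv=f'$. By Taylor's formula, $C^{4,1/2}_{1/2}(Y)$ embeds continuously in
$\mathcal E$. Put $Pf=\chi_ov_o+\chi_\infty v_\infty+v$. \epf

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{K\"ahler forms on the cyclic covering}\label{sec:forms}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $\sigma$ be a unitary Kato datum, and let $\eps_1,\dots,\eps_b$ be small
positive numbers, extended periodically. No relation between their sizes is
assumed. Put $\eps=\max\eps_j$ and $S=S(\sigma,(\eps_j))$. In this section
and the next, the constants $C$ and the required smallness of $\eps$ depend
only on a ball where all $\sigma_j$ are defined, and on a bound for
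$|\sigma_j|$ on this ball.

\subsection{Cores and necks}

Near $o_j\in Y_j$ we use the coordinate $\zeta=\sigma_j^{-1}(\xi)$. It is
related to the coordinate $z$ of $Y_{j+1}$ by $\zeta=\eps_jz$. The infinite
cyclic covering $\tilde S$ is the union of the {\bf cores}
\[
 K_j=\big\{|z|\leq2\eps_{j-1}^{-1/4}\big\}\setminus
     \big\{|\zeta|<\tfrac12\eps_j^{1/4}\big\}\ \subset\ Y_j
\]
and the {\bf necks}
\[
 N_j=\big\{\eps_j^{3/4}\leq|\zeta|\leq\eps_j^{1/4}\big\}
    =\big\{\eps_j^{-1/4}\leq|z|\leq\eps_j^{-3/4}\big\}.
\]
On $N_j$, the letter $\zeta$ always refers to $Y_j$ and the letter $z$ to
$Y_{j+1}$. The neck $N_j$ overlaps $K_j$ where
$|\zeta|\geq\frac12\eps_j^{1/4}$, and it overlaps $K_{j+1}$ where
$|\zeta|\leq2\eps_j^{3/4}$. The generator $\gamma$ of the deck group shifts
$j$ by $b$.

On $N_j$ we use the weight
\[
 W=|\zeta|^{1/2}+|z|^{-1/2}\leq2\eps^{1/8}.
\]
On the overlaps it is uniformly comparable with the weight $w$ of the
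adjacent core. Let $\mathcal B$ be the Banach space of $\gamma$-invariant
functions of class $C^{0,1/2}$ on $\tilde S$. Its norm is the maximum of
the norms of $w\,\mathcal C^0(K_j)$ and $W\mathcal C^0(N_j)$.

Fix a smooth function $\psi:\R\to[0,1]$, equal to 0 on $(-\infty,1]$ and to
1 on $[2,\infty)$. Define a partition of unity $(\chi_j)$ on $\tilde S$ by
$\chi_j=1$ on $K_j$, and by
\[
 \chi_j=\psi\big(\eps_j^{-1/2}|\zeta|\big),\qquad \chi_{j+1}=1-\chi_j
 \qquad\text{on } N_j .
\]
We also need two wider cut-off functions on $N_j$:
\[
 \eta^+=\psi\big(\tfrac12\eps_j^{-3/4}|\zeta|\big),\qquad
 \eta^-=\psi\big(\tfrac12\eps_j^{1/4}|\zeta|^{-1}\big).
\]
We have $(\eta^+,\eta^-)=(1,0)$ on $N_j\cap K_j$, and
$(\eta^+,\eta^-)=(0,1)$ on $N_j\cap K_{j+1}$. Moreover, $\eta^+=1$ on the
support of $\chi_j$, and $\eta^-=1$ on the support of $\chi_{j+1}$.

\subsection{The form $\omega_f$}

Let $f\in\mathcal B$ have small norm. Extend $f_j:=\chi_jf$ by zero to
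$Y_j\setminus o_j$. On the support of $\chi_j$ in either adjacent neck, $W$
is uniformly comparable with the weight $w$ of $Y_j$. So
$\|f_j\|_{\mathcal F}\leq C\|f\|$. Put
\[
 u_j=Pf_j\in\mathcal E .
\]
For a function $v$ near $o_j$, let $Tv$ be its Taylor polynomial of order 2
in $\zeta,\bar\zeta$, and let $Rv=v-Tv$. A real polynomial of degree at
most 2 is the sum of a Hermitian form and a pluriharmonic polynomial. Let
$h_j$ be the sum of $|\zeta|^2$ and the Hermitian part of $Tu_j$. By Lemma
\ref{lem:burns}, and because $d\sigma_j(0)$ is unitary, near $o_j$ we have
\begin{equation}\label{eq:taylor}
 \omega_H+\ddb u_j=\ddb\big(h_j(\zeta)+R(\phi_H+u_j)\big)
 \quad\text{for every } H\in\mathcal H .
\end{equation}
Let $\kappa_j$ be the value of $h_j$ on the vector $(1,0)$, and set
\[
 H_{j+1}=h_j/\kappa_j\in\mathcal H,\qquad
 c_0=1,\qquad c_{j+1}=\kappa_j\eps_j^2c_j .
\]
These definitions are not circular, since $h_j$ does not involve $H_j$.
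Define
\begin{equation}\label{eq:omega}
 \omega_f=
 \begin{cases}
  c_j\,(\omega_{H_j}+\ddb u_j)&\text{on } K_j,\\[1mm]
  c_j\,\ddb\,(h_j(\zeta)+V_j)&\text{on } N_j,
 \end{cases}
\end{equation}
where
\[
 V_j=\eta^+R(\phi_{H_j}+u_j)
 +\kappa_j\eps_j^2\,\eta^-\Big(\frac{\log H_{j+1}(z)}{\det H_{j+1}}+u_{j+1}\Big).
\]

\begin{claim}\label{cl:omega}
The form $\omega_f$ is a well defined closed $(1,1)$-form on $\tilde S$,
with local potentials of class $C^{4,1/2}$. It satisfies
\begin{equation}\label{eq:monodromy}
 \gamma^*\omega_f=\Big(\prod_{j=1}^b\kappa_j\eps_j^2\Big)\,\omega_f .
\end{equation}
\end{claim}

\pf On $N_j\cap K_j$ the two expressions in \eqref{eq:omega} agree by
\eqref{eq:taylor}. On $N_j\cap K_{j+1}$ they agree because
$c_jh_j(\zeta)=c_{j+1}H_{j+1}(z)$. All ingredients except $c_j$ are
periodic in $j$, which gives \eqref{eq:monodromy}. \epf

Let $r_j$ be the function $r$ on $Y_j$. The positive function
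\[
 \rho_f=\sum_j\chi_j\,c_j\,r_j^2
\]
is multiplied under $\gamma$ by the same constant as $\omega_f$. Hence
$\rho_f^{-1}\omega_f$ descends to $S$. When $\omega_f$ is positive, so that
its scalar curvature is defined, the function
\[
 \mathcal N(f)=\rho_f\,s(\omega_f)
\]
also descends to $S$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The scalar curvature equation}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The main estimate}

Let $\mathcal B_\delta\subset\mathcal B$ be the closed ball of radius
$\delta$. We say that a map $G$ from $\mathcal B_\delta$ to a normed space
is {\bf small} if $\|G(0)\|\leq C\eps^{1/8}$ and the Lipschitz constant of
$G$ is at most $C$. We say that $G$ is {\bf negligible} if, in addition,
its Lipschitz constant is at most $C(\delta+\eps^{1/8})$. A small map is
bounded by $C(\delta+\eps^{1/8})$. Therefore, a bounded bilinear product of
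two small maps is negligible.

\begin{proposition}\label{prop:est}
For sufficiently small $\delta$ and $\eps$, the form $\omega_f$ is positive
for all $f\in\mathcal B_\delta$, and the map $f\mapsto\mathcal N(f)-f$ from
$\mathcal B_\delta$ to $\mathcal B$ is negligible.
\end{proposition}

\pf The maps $u_j$, $h_j-H_{\rm st}$, $\kappa_j-1$ and $H_j-H_{\rm st}$
vanish at $f=0$ and are small.

\medskip

{\bf Step 1: the cores.} On $K_j$ the form $\omega_f$ is positive, and
\[
 \mathcal N(f)-f=\mathcal S(H_j,u_j)-r^2Lu_j .
\]
By Lemma \ref{lem:S}, the right hand side is a smooth function of
$(H_j,u_j)$ which vanishes at $(H_{\rm st},0)$ together with its
differential. So it is negligible as a map to $\mathcal F$.

\medskip

{\bf Step 2: the potential on a neck.} Write $V_j=V'+V''$, where
\begin{align*}
 V'&=\eta^+Ru_j+\eps_j^2\,\eta^-u_{j+1},\\
 V''&=\eta^+R\phi_{H_j}
  +\kappa_j\eps_j^2\,\eta^-\frac{\log H_{j+1}(z)}{\det H_{j+1}}
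  +(\kappa_j-1)\,\eps_j^2\,\eta^-u_{j+1}.
\end{align*}
We measure these functions in $|\zeta|^2W\mathcal C^4(N_j)$. The cut-off
functions are uniformly bounded in $\mathcal C^4$, and
$\eps_j^2=|\zeta|^2|z|^{-2}$. The functions $Ru_j$ and $\eps_j^2u_{j+1}$
have norms at most $C\|f\|$ in $|\zeta|^{5/2}\mathcal C^4$ and
$|\zeta|^2|z|^{-1/2}\mathcal C^4$ respectively. Hence the linear map $V'$
is small, and the third term of $V''$ is negligible. The first two terms of
$V''$, and their derivatives with respect to $H_j$, $H_{j+1}$ and
$\kappa_j$, have norm at most
\[
 C\sup_{N_j}\frac{|\zeta|+|z|^{-2}\log|z|}{W}\leq C\eps^{1/8}.
\]
Thus $V''$ is negligible and $V_j$ is small. In particular, $\omega_f$ is
positive on $N_j$.

\medskip

{\bf Step 3: the linear term.} We claim that
\begin{equation}\label{eq:linear}
 \big\|\,|\zeta|^2\Delta^2V'+f\,\big\|_{W\mathcal C^0(N_j)}
 \leq C\eps^{1/4}\|f\|,
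\end{equation}
where $\Delta$ is taken in the coordinate $\zeta$. In this coordinate, the
Burns metric of $Y_j$ is smooth and equal to the standard one at the
origin, and $r_j^2=|\zeta|^2(1+O(|\zeta|))$. The function $L(Tu_j)$ is
smooth, and its $C^1$ norm is at most $C\|f\|$. So the equation
$r_j^2Lu_j=f_j$ gives
\[
 -|\zeta|^2\Delta^2Ru_j=f_j+O\big(|\zeta|^{3/2}\|f\|\big).
\]
In the same way, the equation for $u_{j+1}$ gives
\[
 -|\zeta|^2\Delta^2(\eps_j^2u_{j+1})=-|z|^2\Delta_z^2u_{j+1}
 =f_{j+1}+O\big(|z|^{-5/2}\|f\|\big).
\]
Both error terms are estimated in the corresponding weighted
$\mathcal C^0$ norms, and both are $O(\eps^{1/4}W\|f\|)$. Also,
$\eta^+f_j+\eta^-f_{j+1}=f$.

It remains to bound the terms containing derivatives of $\eta^\pm$. On the
support of $d\eta^+$ we have $|\zeta|\leq4\eps_j^{3/4}$, hence
$|\zeta|^{1/2}\leq C\eps^{1/4}W$. On the support of $d\eta^-$ we have
$|\zeta|\geq\frac14\eps_j^{1/4}$, hence $|z|^{-1/2}\leq C\eps^{1/4}W$.
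Together with the bounds on $Ru_j$ and $\eps_j^2u_{j+1}$ from Step 2, this
proves \eqref{eq:linear}.

\medskip

{\bf Step 4: the non-linear terms.} Denote by $JV$ the collection of scaled
derivatives $|\zeta|^{k-2}\nabla^kV$, $k=2,3,4$. By homogeneity,
$|\zeta|^2s(\ddb(h+V))$ is a fixed smooth function of $(h,JV)$ near
$(H_{\rm st},0)$, and it vanishes when $JV=0$. Therefore
\[
 |\zeta|^2s\big(\ddb(h_j+V_j)\big)
 =-|\zeta|^2\Delta^2V_j+M(h_j,JV_j)\cdot JV_j,
\]
where $M$ is smooth and $M(H_{\rm st},0)=0$. The map $JV_j$ is small in
$W\mathcal C^0$, and $M(h_j,JV_j)$ is small in $\mathcal C^0$. So their
product is negligible. By Steps 2 and 3,
\[
 c_j|\zeta|^2s(\omega_f)=f+G(f)\quad\text{on } N_j,
\]
with $G$ negligible in $W\mathcal C^0(N_j)$. Finally,
$\rho_f=c_j|\zeta|^2(1+\tau)$, where
\[
 \tau=\chi_j\big(r_j^2|\zeta|^{-2}-1\big)+\chi_{j+1}(\kappa_j-1)
\]
is small in $\mathcal C^0$. Hence $\mathcal N(f)-f=G+\tau\,(f+G)$ is
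negligible on $N_j$. \epf

\subsection{Existence for long necks}

\begin{theorem}\label{thm:main}
For each Kato datum $\sigma$ there is $t_0>0$ such that $S(\sigma,t)$ admits
an ASD Hermitian metric whenever $0<|t_j|<t_0$ for all $j$. The same $t_0$
works for all data which are sufficiently close to $\sigma$, uniformly on a
given ball around the origin.
\end{theorem}

\pf By Lemma \ref{lem:unitary} we may assume that $\sigma$ is unitary. The
arguments of the $t_j$ can be absorbed into the $\sigma_j$, which remain
unitary and satisfy the same bounds. So we are in the setting of Section
\ref{sec:forms}, with $\eps_j=|t_j|$, and the constants are the same for
all nearby data.

Let $C$ be the constant in Proposition \ref{prop:est}. Choose $\delta$, and
then $\eps$, so small that $C(\delta+\eps^{1/8})\leq\frac12$ and
$C\eps^{1/8}\leq\frac\delta2$. Then $f\mapsto f-\mathcal N(f)$ is a
contraction of $\mathcal B_\delta$ into itself. Its fixed point satisfies
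$s(\omega_f)=0$.

Locally $\omega_f=\ddb\phi$ with $\phi\in C^{4,1/2}$, and the function
$\log\det(\phi_{i\bar j})$ is harmonic for $\omega_f$. Apply Schauder
estimates alternately to this linear equation and to the differentiated
Monge--Amp\`ere equation for $\phi$. This shows that $\phi$ is smooth. Thus
$\rho_f^{-1}\omega_f$ is a smooth Hermitian form on $S$, locally conformal
to a scalar-flat K\"ahler form. It is therefore anti-self-dual. \epf

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Surfaces of expanding type}\label{sec:exp}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Blocks}

An intermediate type is, in a unique way, a cyclic concatenation of
{\bf blocks}
\[
 \sF^n\,\sA\,\mathsf w,\qquad n\geq1,
\]
where $\mathsf w$ is a word in $\sA$ and $\sB$, possibly empty. The blocks
correspond to the branches of the dual graph.

Consider a block of length $m$. Let $D_0$ be the exceptional curve through
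its first centre, and let $D_1,\dots,D_m$ be the curves created by blowing
up its centres. Attach to $D_l$ a vector $v_l\in\Z^2$ as follows. For
$0\leq l\leq n$ put $v_l=(1,l)$. For $l>n$, the centre which gives $D_l$
lies on two of the earlier curves, and $v_l$ is the sum of their vectors.
Write $v_m=(p,q)$. This vector lies in the open cone spanned by $(1,n-1)$
and $(1,n)$, so the number
\[
 e=p-\frac qn
\]
is positive.

\begin{definition}\label{def:exp}
Let $e_1,\dots,e_N$ be the numbers attached in this way to the blocks of an
intermediate type. The type is called {\bf expanding} if $e_1\cdots e_N>1$.
\end{definition}

\begin{example}
The germ $(x^p(1+y),\lambda x)$, $p\geq2$, has type $\sF\sA\sB^{p-2}$. Here
$n=1$, $v_m=(p,1)$ and $e=p-1$. The type is expanding for $p\geq3$.
\end{example}

Each block is toric. Indeed, choose coordinates $(x,y)$ at its first centre
such that $D_0=\{x=0\}$, and such that the curve $\{y=0\}$ passes through
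all $n$ free centres of the block. Then every centre of the block is a
fixed point of the torus. The composition of the $m$ blow-ups is a toric
morphism $\pi:Z\to\C^2$, and $v_l$ generates the ray of $D_l$. Both fixed
points of $D_m$ lie on other exceptional curves. The first centre of the
next block is free, so it lies in the open orbit of $D_m$.

\subsection{Proof of Theorem \ref{thm:B}}

Choose such coordinates for all blocks, periodically. Then $S$ is defined
by the germ
\[
 \Phi=(\pi_1\circ\iota_1)\circ\dots\circ(\pi_N\circ\iota_N).
\]
Here $\pi_i:Z_i\to\C^2$ is the toric morphism of the $i$-th block. The germ
$\iota_i$ maps $(\C^2,0)$ isomorphically onto the germ of $Z_i$ at a point
in the open orbit of its last exceptional curve, and sends $\{x=0\}$ to
this curve. Let $v_{i,l}$, $n_i$ and $(p_i,q_i)$ be the vectors and numbers
of the $i$-th block, with $i\in\Z/N\Z$. For $v=(v',v'')\in\Z^2$ and
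$a\in\C^*$, denote by $a^v$ the element $\diag(a^{v'},a^{v''})$ of the
torus. It acts on $\C^2$ and on $Z_i$.

\medskip

{\bf Step 1: a convergent family of data.} Take
$a=(a_1,\dots,a_N)\in(0,1]^N$, and put
\[
 \iota_i^{\,a}=a_{i+1}^{-(p_i,q_i)}\circ\iota_i\circ a_{i+1}^{(1,0)} .
\]
The toric chart of the ray $(p_i,q_i)$ is $\C\times\C^*$, and
$a_{i+1}^{(p_i,q_i)}$ acts there by multiplying the first coordinate by
$a_{i+1}$. In this chart $\iota_i=(xA(x,y),B(x,y))$, with $A(0)\neq0$ and
$\partial_yB(0)\neq0$. Therefore
\[
 \iota_i^{\,a}(x,y)=\big(xA(a_{i+1}x,y),\ B(a_{i+1}x,y)\big).
\]
These germs all send the origin to the same point. As $a\to0$ they
converge, uniformly on a fixed ball, to the invertible germ
$(xA(0,y),B(0,y))$.

Consider the tower defined by the maps $\pi_i$ and $\iota_i^{\,a}$. At each
centre take the toric coordinates, and apply a linear map, independent of
$a$, which makes the next centre the direction of the first axis. This
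gives Kato data $\sigma^a$, which converge to a Kato datum $\sigma^0$ as
$a\to0$.

Scalar multiplication by $t$ in the coordinates at the $l$-th centre of the
$i$-th block is the action of $t^{v_{i,l}}$, and the preceding blow-downs
of the block are equivariant. Index the parameters in \eqref{eq:germ} by
the pairs $(i,l)$, $l\geq1$. Then $\Phi_{\sigma^a,t}$ is conjugate to the
composition, over $i=1,\dots,N$, of the germs
\begin{equation}\label{eq:stretched}
 \Big(\prod_l t_{i,l}^{\,v_{i,l}}\Big)\circ\pi_i\circ\iota_i^{\,a}.
\end{equation}
On the other hand, $\Phi$ is conjugate to the composition of the germs
\begin{equation}\label{eq:conjugated}
 a_i^{-(1,0)}\circ\pi_i\circ\iota_i\circ a_{i+1}^{(1,0)}
 =\Big(a_i^{-(1,0)}\,a_{i+1}^{(p_i,q_i)}\Big)\circ\pi_i\circ\iota_i^{\,a}.
\end{equation}
Write $a_i=\exp(-\lambda_i)$ and $t_{i,l}=\exp(-\ell_{i,l})$. Comparing
\eqref{eq:stretched} and \eqref{eq:conjugated}, we see that
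$S(\sigma^a,t)\cong S$ as soon as
\begin{equation}\label{eq:balance}
 \sum_l\ell_{i,l}\,v_{i,l}=\lambda_{i+1}(p_i,q_i)-\lambda_i(1,0)
 \qquad\text{for all } i .
\end{equation}

\medskip

{\bf Step 2: a positive solution of \eqref{eq:balance}.} Since
$e_1\cdots e_N>1$, there are positive numbers $\lambda_i$ with
$\lambda_i<e_i\lambda_{i+1}$ for all $i\in\Z/N\Z$. The right hand side of
\eqref{eq:balance} equals
\[
 \frac{q_i\lambda_i}{n_ie_i}\,(1,n_i)
 +\Big(\lambda_{i+1}-\frac{\lambda_i}{e_i}\Big)(p_i,q_i),
\]
and both coefficients are positive. The vectors $(1,n_i)$ and $(p_i,q_i)$
are linearly independent, and both occur among the $v_{i,l}$ with $l\geq1$.
Give the other vectors sufficiently small positive coefficients, and solve
for these two. This gives a solution of \eqref{eq:balance} in which all
$\lambda_i$ and $\ell_{i,l}$ are positive.

The system \eqref{eq:balance} is homogeneous. Multiplying our solution by a
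large number, we make $a$ and $t$ arbitrarily small, while keeping
$S(\sigma^a,t)\cong S$. Theorem \ref{thm:main}, applied to the data close
to $\sigma^0$, now gives an ASD Hermitian metric on $S$. \epf

\begin{remark}
By \eqref{eq:monodromy}, the monodromy factors of these metrics tend to
zero. Hence infinitely many different Lee classes on $S$ are realized by
ASD Hermitian metrics.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix. Most types are expanding}\label{sec:count}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Here we prove Theorem \ref{thm:C}. Put $x_0=\frac{3-\sqrt5}2$, so that
$(1-x_0)^2=x_0$ and $x_0<\frac12$.

The transition matrix of words in $\sF,\sA,\sB$ without $\sF\sB$ has
eigenvalues $x_0^{-1}$, $x_0$ and $0$. Hence there are at least
$(x_0^{-b}-1)/b$ types of length $b$. At most $2^b$ of them are not
intermediate. It remains to count the non-expanding intermediate types.

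For a block $\sF^n\sA\mathsf w$ write $(p,q)=k\,(1,n-1)+k'(1,n)$. Then
$e=k/n$. As $\mathsf w$ runs through the $2^l$ words of length $l$, the
fraction $k'/k$ runs through the level $l$ of the Stern--Brocot tree, whose
level $0$ is $1/1$. For $l\geq1$, this level contains exactly one fraction
with $k=1$, namely $(l+1)/1$, and exactly one with $k=2$, namely
$(2l-1)/2$. So the sum of $1/k$ over this level is at most
\[
 1+\frac12+\frac{2^l-2}3=\frac{2^l}3+\frac56 .
\]
Let $\Gamma(x)=\sum x^m/e$, where the sum is over all blocks and $m$ is the
length of the block. For $0<x<\frac12$ we obtain
\[
 \Gamma(x)\leq\frac{x}{(1-x)^2}\cdot x\cdot
 \Big(1+\frac13\cdot\frac{2x}{1-2x}+\frac56\cdot\frac x{1-x}\Big).
\]
At $x=x_0$ the right hand side is
\[
 \frac{11+9\sqrt5}{18+6\sqrt5},
\]
which is less than 1 because $3\sqrt5<7$. Hence $\Gamma(x_1)<1$ for some
$x_1\in(x_0,\frac12)$.

Every non-expanding intermediate type is represented by a sequence of
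blocks with $\prod e_i^{-1}\geq1$. The number of such types of length $b$
is therefore at most the coefficient of $x^b$ in $\sum_N\Gamma(x)^N$. This
coefficient is at most $x_1^{-b}/(1-\Gamma(x_1))$. Theorem \ref{thm:C}
follows, for any $\vartheta$ with $x_0/x_1<\vartheta<1$. \epf

\end{document}
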